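\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\Act}{{\mathcal A}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\ve}{\varepsilon}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\spinc}{spin$^c$}

\begin{document}

\title[A uniform bound for Reeb chords]{The Chord Problem in dimension three: a uniform bound for the shortest chord}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every contact form $\lambda$ on a closed three dimensional manifold we show that there is a constant $C$ such that every Legendrian knot has a Reeb chord of length at most $C$. This answers a question of E. Shelukhin. No assumption is made on the contact structure or on the knot, and one constant works for all forms $f\lambda$ with a given bound on $|\log f|$. In particular, a nondegenerate Reeb flow has finitely many periodic orbits such that every Legendrian knot avoiding them has a chord with distinct end points.
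\end{abstract}
\maketitle

\parindent0ex
\parskip1ex plus0.4ex minus0.2ex

\section{Introduction}

Throughout this paper $M$ is a closed connected three dimensional manifold and $\lambda$ is a contact form on it. We orient $M$ by $\lambda\wedge d\lambda$. The Reeb vector field $X_\lambda$ spans the kernel of $d\lambda$ and is normalized by $\lambda(X_\lambda)=1$. A knot $\LL\subset M$ is Legendrian if $\lambda$ vanishes on its tangent vectors. A Reeb chord of length $T>0$ is a trajectory $x:[0,T]\to M$ of $X_\lambda$ with $x(0),x(T)\in\LL$. As in C. Abbas' paper \cite{Abbas}, we call the chord characteristic if $x(0)\neq x(T)$. For a mechanical system with two degrees of freedom, the motions between two positions of rest are chords. For the geodesic flow of a surface, so are the geodesics which leave a cooriented wave front and return to it in the normal direction.

V.I. Arnold \cite{Arnold} conjectured that every Legendrian knot in the standard three--sphere has a chord, for each contact form. K. Mohnke \cite{Mohnke} proved this, and K. Cieliebak \cite{Cieliebak} related the problem to handle attaching. On general tight manifolds Abbas \cite{Abbas} found characteristic chords for unknots with maximal Thurston--Bennequin number which bound a sufficiently small disk. M. Hutchings and C.H. Taubes \cite{HT1}, \cite{HT2} then proved that every Legendrian knot in every closed contact three manifold has a chord. There are infinitely many if the flow has a Birkhoff section \cite{CHR}.

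These general results do not say how long one has to wait for the first chord. Mohnke's proof does: it gives a bound which is the same for all Legendrians. Such uniform bounds are now also known for boundaries of Liouville domains with vanishing symplectic homology \cite{Zhou}, for certain unit cotangent bundles including those of tori \cite{BC}, \cite{GZ}, and for many prequantization spaces \cite{Shelukhin}. Each of these proofs depends on a special property of the contact structure. E. Shelukhin \cite[section 1]{Shelukhin} asked whether a uniform bound holds on every closed contact three manifold. F. Bro\'ci\'c and D. Cant \cite[section 1.5]{BC} point to the unit cotangent bundles of surfaces of genus at least two as a case which their methods do not reach. Our main result answers Shelukhin's question.

\begin{theorem}\label{main-result}
Let $\lambda$ be a contact form on a closed connected three dimensional manifold $M$. There is a constant $C$ such that every Legendrian knot in $M$ has a Reeb chord of length at most $C$.

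More generally, for every $K\ge1$ there is a constant $C(\lambda,K)$ such that for every smooth function $f:M\to[1/K,K]$, every Legendrian knot has a chord of $X_{f\lambda}$ of length at most $C(\lambda,K)$.
\end{theorem}

The first consequence concerns the problem in the form considered in \cite{Abbas}. Recall that $\lambda$ is nondegenerate if no periodic orbit, simple or iterated, has $1$ as an eigenvalue of its linearized return map.

\begin{corollary}\label{distinct}
If $\lambda$ is nondegenerate, there are a constant $C$ and a finite union $P$ of periodic orbits such that every Legendrian knot in $M\setminus P$ has a characteristic chord of length at most $C$.
\end{corollary}

The second consequence does not mention Reeb flows. It says that a Legendrian knot which keeps moving positively at a controlled speed must run into its own trace within a bounded time.

\begin{corollary}\label{isotopy}
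Let $x_t:S^1\to M$, $0\le t\le T$, be a smooth family of Legendrian embeddings with pairwise disjoint images and with $1/K\le\lambda(\partial_tx_t)\le K$. Then $T<C(\lambda,2K)$.
\end{corollary}

{\bf Remarks}:\\
The contact structure in theorem \ref{main-result} may be overtwisted, and the knot may represent any homology class. The constant is read off from the embedded contact homology of $M$, see theorem \ref{quantitative}. It cannot be bounded in terms of the smallest period alone. Indeed, on a flat rectangular torus with sides $1$ and $h>1$, the unit conormal of a closed geodesic of length $1$ has no chord shorter than $h$.

The knots allowed in corollary \ref{distinct} form an open and dense set of Legendrian knots. In general one cannot insist on distinct end points, even on the standard sphere, see \cite{Kang}. Our proof uses both bounds on $f$, and we do not know whether the upper bound alone would suffice.

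The main tools are the cobordism maps of Hutchings and Taubes. Their proof performs one Legendrian surgery along $\LL$. In the absence of chords the induced map on embedded contact homology is an isomorphism, and this contradicts the surgery exact triangle. The action at which the contradiction appears depends on the knot. We perform surgeries along many parallel copies of $\LL$ and use the spheres of self--intersection $-2$ which they create. This moves the contradiction into a finite dimensional piece of the homology of $M$ itself, which is fixed before the knot is chosen.

\section{The surgery method}

The plan is as follows. If $\LL$ has no short chords, then the homology of small action is unchanged by any number of surgeries along parallel copies of $\LL$. We prove this in the present section. In section \ref{spheres} we show that the spheres formed by neighboring handles force the $U$--map to factor through the surgery maps. In section \ref{proof} we show that such a factorization is impossible.

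We first collect the published results we need. All homology theories of Floer type have coefficients in $\F=\Z/2$. Three manifolds are closed, connected and oriented. A cobordism from $Y_+$ to $Y_-$ is a compact connected oriented four manifold $X$ with $\partial X=Y_+-Y_-$. We write
\[
H(Y)=\bigoplus_{\ft}H(Y,\ft),\qquad H(Y,\ft)=\widehat{HM}{}^{-*}(Y,\ft),
\]
for monopole Floer cohomology, where $\ft$ runs over the \spinc\ structures. Up to a shift of degrees this is the `to' version of the monopole Floer homology of $-Y$. A \spinc\ structure $\ft$ is called torsion if $c_1(\ft)$ is a torsion class.

\begin{theorem}\label{monopole}
{\bf (Monopole Floer homology)}
\begin{enumerate}
\item Each $H(Y,\ft)$ is an $\F[U]$--module. Every element is killed by a power of $U$, and the kernel of $U$ on $H(Y)$ is finite dimensional.
\item If $\ft$ is torsion, then $H(Y,\ft)$ is graded by $\Q$, the map $U$ has degree $-2$, and there are nonzero classes of arbitrarily large degree.
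\item A cobordism $X$ with a \spinc\ structure $\fs$ induces an $\F[U]$--linear map $F_{X,\fs}:H(Y_+,\fs|_{Y_+})\to H(Y_-,\fs|_{Y_-})$, which we extend by zero to $H(Y_+)$. The sum $F_X=\sum_{\fs}F_{X,\fs}$ is finite on each element, and it is the identity for a product. If both restrictions of $\fs$ are torsion, then the degree of $F_{X,\fs}$ is $c_1(\fs)^2/4$ plus a constant depending only on $X$.
\item If $X$ is the composition of $X'$ and $X''$, then $F_{X',\fs'}\circ F_{X'',\fs''}$ is the sum of the maps $F_{X,\fs}$ over all $\fs$ which restrict to $\fs'$ and $\fs''$.
\item Let $X=([0,1]\times Y)\#\overline{{\bf CP}}{}^2$. If $c_1(\fs)$ has the value $j$ on the exceptional sphere, then $F_{X,\fs}$ is multiplication by $U^{(j^2-1)/8}$ on $H(Y,\fs|_Y)$.
\item There is a sequence of $\F[U]$--modules $H(Y)\to H(Y\#{\bf RP}^3)\to H(Y)$ which is exact in the middle.
\end{enumerate}
\end{theorem}

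{\bf Proof:} For (1)--(5) see \cite{KM}, in particular sections 3, 23, 26, 28.3, 35.1 and 39.3. Statement (6) is the exact triangle of \cite[theorem 2.4]{KMOS} for the surgeries with coefficients $\infty,-2,-1$ on an unknot. \qed

By the Mayer--Vietoris sequence, the sum in (4) has at most one term if every integral first cohomology class of the middle three manifold extends over $X'$ or over $X''$.

Now let $\lambda$ be a nondegenerate contact form on $Y$. The generators of embedded contact homology are the finite sets $\Theta$ of simple periodic orbits with positive multiplicities, where hyperbolic orbits have multiplicity one. The action $\Act(\Theta)$ is the total period. It belongs to the closed discrete set $\Spec(\lambda)$ of finite sums of periods. The differential lowers the action, so the finitely many generators of action less than $L$ span a subcomplex. Its homology is denoted by $ECH^L(Y,\lambda)$, see \cite{Hutchings}.

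\begin{theorem}\label{taubes}
{\bf (Taubes' isomorphism)}\\
The direct limit of the groups $ECH^L(Y,\lambda)$ is isomorphic to $H(Y)$. The isomorphism respects the splitting by \spinc\ structures, the relative gradings and the $U$--maps.
\end{theorem}

{\bf Proof:} See \cite{Taubes}. \qed

We denote by $W^L(Y,\lambda)\subset H(Y)$ the image of $ECH^L(Y,\lambda)$. This is a finite dimensional subspace. It is invariant under $U$, because the $U$--map of embedded contact homology lowers the action. It is the sum of its intersections with the spaces $H(Y,\ft)$, and for torsion $\ft$ these intersections are graded subspaces.

An exact cobordism from $(Y_+,\lambda_+)$ to $(Y_-,\lambda_-)$ is a cobordism with a one--form $\theta$ such that $d\theta$ is symplectic and $\theta|_{Y_\pm}=\lambda_\pm$. On its completion we use compatible almost complex structures $J$ which are cylindrical on the ends. A product region is a subset $[0,\ve]\times Z$, reaching from $Y_-$ to $Y_+$, with the following properties: we have $\theta=e^s\lambda_-$, the structure $J$ preserves $\ker\lambda_-$ and is independent of $s$ on it, and $J\partial_s=h(s)X_{\lambda_-}$ with $h>0$. A periodic orbit in $Z$ then gives a holomorphic cylinder in the completion, called a product cylinder.

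\begin{theorem}\label{cobordism}
{\bf (Filtered cobordism maps)}\\
An exact cobordism $X$ between nondegenerate contact forms induces maps
\[
\Phi^L:ECH^L(Y_+,\lambda_+)\longrightarrow ECH^L(Y_-,\lambda_-)
\]
with the following properties.
\begin{enumerate}
\item They commute with the maps which increase $L$, and their direct limit is $F_X$.
\item They are compatible with composition and scaling. For $c>1$, the part of the symplectization between $c\lambda$ and $\lambda$ induces the natural map $ECH^L(Y,c\lambda)=ECH^{L/c}(Y,\lambda)\to ECH^L(Y,\lambda)$.
\item If $J$ is generic on the two ends, then $\Phi^L$ is induced by a chain map of the following kind. The coefficient from $\Theta_+$ to $\Theta_-$ is $0$ if there is no broken $J$--holomorphic curve from $\Theta_+$ to $\Theta_-$. It is $1$ if the only such curve is a union of covers of product cylinders.
\item Each single map $F_{X,\fs}$ sends $W^L(Y_+,\lambda_+)$ into $W^L(Y_-,\lambda_-)$.
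\end{enumerate}
\end{theorem}

{\bf Proof:} See \cite{HT1} and \cite[theorem 1.9]{HT2}. Property (4) holds because $\Phi^L$ is the sum of filtered maps, one for each \spinc\ structure, with direct limits $F_{X,\fs}$. See the construction in \cite[section 5]{HT2}, and \cite{CGHR} for this decomposition. \qed

The next proposition is a version with bounded action of the surgery argument of \cite{HT1}. We give the proof, since we have to iterate the construction.

\begin{proposition}\label{surgery}
{\bf (Surgery without short chords)}\\
Let $\lambda$ be a nondegenerate contact form on $Y$. Let $\Lambda$ be a finite set of positive numbers, disjoint from $\Spec(\lambda)$, with maximum $T$. Assume that the Legendrian knot $\LL$ has no chord of length at most $T$. Then there is an exact cobordism $X$ from a nondegenerate $(Y',\lambda')$ to $(Y,\lambda)$ such that:
\begin{itemize}
\item $X$ consists of one two--handle, attached along $\LL$ with framing one less than the contact framing,
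\item $\Lambda$ is disjoint from $\Spec(\lambda')$, and $\Phi^L$ is an isomorphism for all $L\in\Lambda$,
\item a small push--off $\LL'$ of $\LL$ along $X_\lambda$ misses the surgery region, is Legendrian in $Y'$, and has no chord of $X_{\lambda'}$ of length at most $T$.
\end{itemize}
\end{proposition}

{\bf Proof:} There are finitely many simple orbits of period at most $T$. They do not meet $\LL$, since they would be chords. Let $Z$ be a union of disjoint closed tubular neighborhoods of these orbits, with $Z\cap\LL=\emptyset$. Choose thinner tubes $Z_1$ so that every trajectory starting on $\partial Z_1$ stays in the interior of $Z$ during the time interval $[0,T]$. These trajectory segments are embedded, because no point of $\partial Z_1$ has period at most $T$. Fix a generic cylindrical almost complex structure $J_-$ for $\lambda$. Let $\ve>0$ be so small that $e^\ve a<b$ whenever $a<b$ belong to $(\Spec(\lambda)\cup\Lambda)\cap[0,T]$. We will decrease $\ve$ once more below.

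{\it The cobordism.} We attach a Weinstein handle \cite{Weinstein}, \cite[section 6.2]{Geiges} to the top of $([0,\ve]\times Y,e^s\lambda)$. The model is $\R^2\times\R^2$ with $\theta=2y\cdot dx+x\cdot dy$. Put $N_\eta=\{|x|=1,\ |y|^2\le\eta\}$. For some $\eta_0$ we may identify $(N_{\eta_0},\theta)$ with a neighborhood of $\LL$ in $(Y\setminus Z,e^\ve\lambda)$, where $\LL=\{y=0\}$. For $\eta<\eta_0$ choose a smooth curve in the quadrant with coordinates $(|x|^2,|y|^2)$ which starts horizontally at $(0,\eta/2)$, along which both coordinates are nondecreasing, and which agrees with $\{|x|^2=1\}$ for $|y|^2\ge\eta$. The surgery replaces $N_\eta$ by the corresponding piece of the hypersurface defined by this curve.

This hypersurface is a regular level set of a function $G(|x|^2,|y|^2)$ with $\partial_1G\le0\le\partial_2G$. The derivative of $x\cdot y$ along its Reeb flow is a positive multiple of
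\[
|y|^2\partial_2G-|x|^2\partial_1G>0.
\]
Hence no periodic orbit stays inside the model. If $\eta$ is small, then every trajectory segment in $Y$ of length at most $T$ with both ends in $N_\eta$ stays in $N_{\eta_0}$. Otherwise we would obtain a chord of length at most $T$ as $\eta\to0$. A periodic orbit in $Y'$ of period at most $T$ which meets the surgery region would therefore stay inside the model. So the orbits of period at most $T$ in $Y'$ are exactly the old ones, with periods multiplied by $e^\ve$.

By compactness $\LL$ has no chord of length at most $T+\sigma$ for some small $\sigma>0$. Let $\LL'$ be the image of $\LL$ under the Reeb flow at time $\sigma$. The trajectories of length $T$ starting on $\LL'$ do not return to $\LL'$. They do not meet $\LL$, so they miss $N_\eta$ for small $\eta$. This gives the last assertion. Finally we make the new form nondegenerate by multiplying it with a function which is $C^\infty$--close to $1$ and equal to $1$ on $Z$, and we adjust the top of $X$ accordingly. The statements about orbits and chords of length at most $T$ persist. For $L\in\Lambda$, the complexes defining $ECH^L(Y',\lambda')$ and $ECH^L(Y,\lambda)$ now have the same generators.

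{\it The induced map.} Choose $J$ so that it equals $J_-$ on the negative end and $[0,\ve]\times Z$ is a product region. The completion of $X$ contains a copy of $\R\times Z$ on which, after reparametrizing $\R$, we have $J=J_-$. The same is true for the symplectization of $Y'$.

Consider a curve inside $\R\times Z$ whose ends have action less than $T$. For homological reasons its positive and negative ends have the same total multiplicity in each tube. Its $d\lambda$--area therefore vanishes, and it is a union of covers of cylinders over periodic orbits. In particular, all other curves with such ends in the symplectization of $Y'$ leave $\R\times Z$. So we can make $J$ generic on the positive end, for actions below $T$, without changing it over $Z$.

Let there be a broken curve from $\Theta_+$ to $\Theta_-$. We measure actions with $\lambda$ and assume $\Act(\Theta_+)<T$. By Stokes' theorem, the nonnegative integrals of $d\lambda'$, $d\theta$ and $d\lambda$ over the parts above, in and below $X$ add up to
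\begin{equation}\label{energy}
e^\ve\Act(\Theta_+)-\Act(\Theta_-).
\end{equation}
By the choice of $\ve$ we have $\Act(\Theta_-)\le\Act(\Theta_+)$. We claim that if $\ve$ is small enough, equality forces all levels to lie in $\R\times Z$, whatever the later choices were.

Suppose not. Then there are such broken curves for a sequence $\ve_k\to0$, with a fixed value $a=\Act(\Theta_\pm)<T$, and each has a component $C_k$ which leaves $\R\times Z$. By exactness $C_k$ has a positive end, so it meets $\R\times\partial Z_1$. After a translation it meets $\{0\}\times\partial Z_1$. Let $C_k'$ be its part in $[-1,1]\times Z$. By (\ref{energy}), both $\int_{C_k'}d\lambda$ and the area of the portion in the product region tend to zero. Outside this region the integral of $\lambda$ over each regular slice of $C_k'$ is at most $e^{\ve_k}a$. Thus
\[
\limsup_{k\to\infty}\int_{C'_k}ds\wedge\lambda\le2a.
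\]
By Gromov compactness for currents \cite[proposition 3.3]{Taubes98}, a subsequence converges, as currents and as sets, to a $J_-$--holomorphic current through a point $(0,p)$ with $p\in\partial Z_1$. The limit has zero $d\lambda$--area, so it is tangent to $\partial_s$ and $X_\lambda$. It therefore contains the product of $(-1,1)$ with the embedded trajectory of length $T$ starting at $p$. This gives $2T\le2a$, a contradiction.

By the claim and theorem \ref{cobordism} (3), the chain map inducing $\Phi^L$ is the identity plus terms which strictly lower $\Act$. Hence it is an isomorphism. \qed

\section{Manipulating \spinc\ structures}\label{spheres}

This section is purely topological. The first lemma is the version for cobordisms of a relation which R. Fintushel and R. Stern \cite{FS} found for the Seiberg--Witten invariants of closed manifolds. We derive it from theorem \ref{monopole}.

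\begin{lemma}\label{relation}
{\bf (The sphere relation)}\\
Let $S$ be an embedded sphere with $S\cdot S=-2$ in the interior of a cobordism $X$. Let $\fu$ be a \spinc\ structure with $\langle c_1(\fu),S\rangle=2n$, and let $\fu^\circ$ be the element of $\fu+\Z\,\PD(S)$ with $\langle c_1(\fu^\circ),S\rangle\in\{0,2\}$. Then
\[
F_{X,\fu}=U^{\lfloor n^2/4\rfloor}F_{X,\fu^\circ}.
\]
\end{lemma}

{\bf Proof:} Join $S$ to $Y=Y_+$ by an arc. A regular neighborhood $V$ of $Y$, the arc and $S$ is a cobordism from $Y$ to $Y\#{\bf RP}^3$. A \spinc\ structure on $V$ is given by its restriction $\ft$ to $Y$ and by the integer $n$. Its restriction to $Y\#{\bf RP}^3$ records exactly $\ft$ and the parity of $n$. Let
\[
\phi_n:H(Y)\to H(Y\#{\bf RP}^3)
\]
be the sum over $\ft$ of the induced maps. Every class in $H^1(Y\#{\bf RP}^3;\Z)$ extends over $V$, and $\fu$ agrees with $\fu^\circ$ outside $V$. By the composition law it suffices to prove $\phi_n=U^{\lfloor n^2/4\rfloor}\phi_\delta$, where $\delta\in\{0,1\}$ is the parity of $n$.

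We find the same cobordism $V$ in the double blow--up $B$ of $[0,1]\times Y$, using the sphere $S=e_1-e_2$, where $e_1,e_2$ are the exceptional spheres. Consider the \spinc\ structures on $B$ with
\[
\langle c_1,e_1\rangle=1-\delta+n,\qquad\langle c_1,e_2\rangle=1-\delta-n.
\]
For fixed $\ft$ and $\delta$ they differ by multiples of $\PD(S)$, so they agree on the complement of $V$. Let $\psi_\delta:H(Y\#{\bf RP}^3)\to H(Y)$ be the sum over $\ft$ of the maps induced by this complement. The blow--up formula gives
\begin{equation}\label{blow-up}
\psi_\delta\phi_n=U^{(n^2+(1-\delta)^2-1)/4}=U^{\lfloor n^2/4\rfloor},\qquad\psi_{1-\delta}\phi_n=0.
\end{equation}
In particular $(\phi_0,\phi_1)$ embeds $H(Y)\oplus H(Y)$ into $H(Y\#{\bf RP}^3)$ as a direct summand, with complement $\ker\psi_0\cap\ker\psi_1$.

Let $r$ be the dimension of the kernel of $U$ on $H(Y)$. The dual of $H(Y)$ is a module with $r$ generators over the principal ideal domain $\F[[U]]$. So on every submodule and every quotient of $H(Y)$ the kernel of $U$ has dimension at most $r$. By theorem \ref{monopole} (6), the kernel of $U$ on $H(Y\#{\bf RP}^3)$ has dimension at most $2r$. Hence $U$ is injective on $\ker\psi_0\cap\ker\psi_1$. As $U$ is locally nilpotent, this complement is zero. Now (\ref{blow-up}) implies $\phi_n=U^{\lfloor n^2/4\rfloor}\phi_\delta$. \qed

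Let $\LL\subset M$ be a framed knot with exterior $E$, meridian $\mu$ and framing longitude $\ell$. Let $\LL_1,\LL_2,\dots$ be parallel copies of $\LL$ with respect to the framing. We attach two--handles along them one after the other, each with framing one less than the given one. Let $Y_n$ be the result of the first $n$ surgeries, so that $Y_0=M$. For $m<n$ let $X_{m,n}$ be the cobordism from $Y_n$ to $Y_m$.

The $j$--th surgery makes the meridian of $\LL_j$ homologous to $\ell$, and $\mu$ is the sum of these meridians. Thus $H_1(Y_n)=H_1(E)/(\mu-n\ell)$. The kernel of $H_1(\partial E)\to H_1(E)$ is infinite cyclic. If $p\mu+q\ell$ denotes a generator, then
\begin{equation}\label{order}
\mbox{$\ell$ generates a subgroup of $H_1(Y_n)$ isomorphic to $\Z/(pn+q)$.}
\end{equation}

The cores of the handles $j$ and $j+1$, together with an annulus between $\LL_j$ and $\LL_{j+1}$, form an embedded sphere $S_j$ in the interior of $X_{j-1,j+1}$. It meets $Y_j$ transversally in $\LL_{j+1}$. The intersection numbers of these spheres can be computed over a tubular neighborhood of $\LL$. So they are the same as for an unlink with framings $-1$:
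\[
S_j\cdot S_j=-2,\qquad S_j\cdot S_{j+1}=1,\qquad S_i\cdot S_j=0\ \mbox{ for }|i-j|>1.
\]

\begin{lemma}\label{shifting}
Let $m\ge r$ be a power of two and put $X=X_{0,2m}$. Let $z\in H(Y_{2m})$ satisfy $U^rF_Xz\neq0$. Then there are \spinc\ structures $\fu_0,\dots,\fu_r$ on $X$ such that $F_{X,\fu_i}z\neq0$ and, with a sign independent of $i$,
\[
\fu_i|_{Y_m}=\fu_0|_{Y_m}\pm i\,\PD(\ell).
\]
\end{lemma}

{\bf Proof:} Put $n_j(\fu)=\frac12\langle c_1(\fu),S_j\rangle\in\Z$. For a vector $k\in\Z^{2m}$ whose entries add up to zero we define
\[
\fu+k:=\fu-\sum_{j=1}^{2m-1}(k_1+\dots+k_j)\,\PD(S_j).
\]
Then $n_j(\fu+k)=n_j(\fu)+k_j-k_{j+1}$. By lemma \ref{relation} the map $F_{X,\fu}$ is unchanged by each of the reflections $\fu\mapsto\fu+n_j(\fu)\PD(S_j)$.

Choose $\kappa\in\Z^{2m}$ with $\kappa_j-\kappa_{j+1}=n_j(\fu)$. The orbit of $\fu$ under the group generated by the reflections consists of the distinct structures $\fu+(\kappa'-\kappa)$, where $\kappa'$ runs over the rearrangements of $\kappa$. If $\kappa$ is not constant, the number of rearrangements is divisible by $\binom{2m}{d}$ for some $0<d<2m$. This is even, since $2m$ is a power of two. As we work modulo two, $F_X$ is the sum of those $F_{X,\fu}$ for which all $n_j(\fu)$ vanish. Hence there is such a structure $\fu_0$ with $U^rF_{X,\fu_0}z\neq0$.

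The map $F_{X,\fu_0+k}$ does not change if we permute the entries of $k$. By lemma \ref{relation} with $n=2$, it is multiplied by $U$ if we replace two neighboring entries $0,0$ by $1,-1$. Let $\fu_i=\fu_0+k$, where $k$ has $i$ entries $1$ among its first $m$ entries, $i$ entries $-1$ among its last $m$ entries, and zeros elsewhere. Then
\[
F_{X,\fu_i}z=U^iF_{X,\fu_0}z\neq0\quad\mbox{for }0\le i\le r.
\]
The only sphere which meets $Y_m$ is $S_m$. It does so in a curve homologous to $\ell$, and $k_1+\dots+k_m=i$. This gives the formula for the restrictions. \qed

\section{Proof of theorem \ref{main-result}}\label{proof}

We attach two numbers to the oriented manifold $M$. Let $r$ be the dimension of the kernel of $U$ on $H(M)$. Let $D$ be the largest degree of a nonzero homogeneous element of this kernel in a torsion \spinc\ structure. By theorem \ref{monopole} both are finite, and $r\ge1$.

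\begin{theorem}\label{quantitative}
Let $\lambda$ be a nondegenerate contact form on $M$, and let $0<L<T$ be numbers outside $\Spec(\lambda)$. Assume the following:
\begin{itemize}
\item[(a)] Different generators of action less than $L$ have different actions.
\item[(b)] For each torsion \spinc\ structure $\ft$, the space $W^L(M,\lambda)\cap H(M,\ft)$ contains a nonzero homogeneous element of degree greater than $D+2(r-1)$.
\item[(c)] Every class in $ECH^L(M,\lambda)$ which vanishes in $H(M)$ vanishes already in $ECH^T(M,\lambda)$.
\end{itemize}
Then every Legendrian knot in $M$ has a chord of length at most $T$.
\end{theorem}

{\bf Proof:} Suppose that $\LL$ has no such chord. Choose a finite set $\Lambda\subset(0,T]\setminus\Spec(\lambda)$ which contains $L$ and $T$ and separates any two elements of $\Spec(\lambda)\cap[0,L]$. We apply proposition \ref{surgery} to $\LL$, then to its push--off $\LL'$, and so on. This produces the manifolds $Y_n$ and $X_{m,n}$ of section \ref{spheres} for the contact framing of $\LL$. Each $Y_n$ carries a nondegenerate form $\lambda_n$, the cobordisms are exact, and they induce isomorphisms on $ECH^{L'}$ for all $L'\in\Lambda$.

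{\it Step 1: The spaces $W_n=W^L(Y_n,\lambda_n)$ are all isomorphic.}

By theorem \ref{cobordism} (1), the map $F_{X_{m,n}}$ sends $W^{L'}(Y_n,\lambda_n)$ onto $W^{L'}(Y_m,\lambda_m)$ for every $L'\in\Lambda$. We claim that it is injective on $W_n$. It is enough to treat $m=0$. Let $y\in ECH^L(Y_n,\lambda_n)$ be a class such that $\Phi^Ly$ vanishes in $H(M)$. By (c) the class $\Phi^Ly$ vanishes in $ECH^T(M,\lambda)$. Since $\Phi^T$ is injective, $y$ vanishes in $ECH^T(Y_n,\lambda_n)$, and hence in $H(Y_n)$. So we have isomorphisms of $\F[U]$--modules
\[
F_{X_{m,n}}:W_n\longrightarrow W_m.
\]
In particular
\begin{equation}\label{kernel}
\dim\ker(U|_{W_n})\le r\quad\mbox{for all }n.
\end{equation}

{\it Step 2: The contact longitude $\ell$ has finite order in $H_1(E)$.}

We have to show that $p=0$ in (\ref{order}). Otherwise there is a power of two $m\ge r$ such that the order of $\ell$ in $H_1(Y_m)$ is finite and greater than $r$. An element $x$ as in (b) satisfies $U^rx\neq0$, because $U$ is injective in degrees greater than $D$. Write $x=F_{X_{0,2m}}z$ with $z\in W_{2m}$, and let $\fu_0,\dots,\fu_r$ be given by lemma \ref{shifting}.

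The handles of $X_{m,2m}$ are attached to $Y_m$ along torsion classes, so every class in $H^1(Y_m;\Z)$ extends over $X_{m,2m}$. Therefore the composition law has a single term:
\[
F_{X_{0,2m},\fu_i}=F_{X_{0,m},\fu_i}\circ F_{X_{m,2m},\fu_i}.
\]
It follows that the classes $F_{X_{m,2m},\fu_i}z$ are nonzero. They belong to $W_m$ by theorem \ref{cobordism} (4). They lie in the \spinc\ structures $\fu_0|_{Y_m}\pm i\,\PD(\ell)$, which are distinct for $0\le i\le r$. So $W_m$ has $r+1$ nonzero direct summands, and $U$ is nilpotent on each of them. This contradicts (\ref{kernel}).

From now on $p=0$, and we may assume $q>0$. The class $\ell$ has order $q$ in $H_1(E)$ and in $H_1(M)$.

{\it Step 3: A commuting family of operators.}

Only two handles are needed for the rest of the proof. Since $\mu-n\ell$ is nonzero in $H_1(E;\Q)$, the map $H_2(E;\Q)\to H_2(Y_n;\Q)$ is onto. Hence a \spinc\ structure on one of our cobordisms is torsion on one of the manifolds $Y_n$ in it if and only if it is torsion on all of them. From now on we consider only such structures. We write $W_n'\subset W_n$ for the sum of the torsion summands. These spaces are graded, and the isomorphisms of step 1 restrict to isomorphisms
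\[
\alpha:W_1'\to W_0',\qquad\beta:W_2'\to W_1'.
\]

Choose an integral two--chain $R$ in $E$ with boundary $q\ell$. Closing up the cores of the first two handles with $-R/q$ gives classes $\Sigma_1\in H_2(X_{0,1};\Q)$ and $\Sigma_2\in H_2(X_{1,2};\Q)$ with
\[
\Sigma_1\cdot\Sigma_1=\Sigma_2\cdot\Sigma_2=-1,\qquad\Sigma_1\cdot\Sigma_2=0,\qquad[S_1]=\Sigma_1-\Sigma_2.
\]
For $u,v\in\Q$ we put
\[
\alpha_u=\sum_{\langle c_1(\fs),\Sigma_1\rangle=u}F_{X_{0,1},\fs},\qquad
\beta_v=\sum_{\langle c_1(\fs),\Sigma_2\rangle=v}F_{X_{1,2},\fs}.
\]
By theorem \ref{cobordism} (4) these are maps $W_1'\to W_0'$ and $W_2'\to W_1'$. Only finitely many are nonzero, and their sums are $\alpha$ and $\beta$. The structures contributing to $\alpha_u$ have $c_1(\fs)^2=-u^2$. So $\alpha_u$ is homogeneous, with
\begin{equation}\label{degree}
\deg\alpha_u=-u^2/4+\mbox{const}.
\end{equation}

The composition $\alpha_u\beta_v$ is the sum of the maps $F_{X_{0,2},\fu}$ for which $c_1(\fu)$ has the values $(u,v)$ on $(\Sigma_1,\Sigma_2)$. For such $\fu$ we have $\langle c_1(\fu),S_1\rangle=u-v$, which must be an even integer. Adding $\PD(S_1)$ to $\fu$ changes $(u,v)$ into $(u-2,v+2)$. Lemma \ref{relation} therefore gives
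\[
\alpha_u\beta_v=\alpha_v\beta_u,\qquad\alpha_{u+2}\beta_{u-2}=U\alpha_u\beta_u.
\]
It also shows that $\alpha_u\beta_v$ is zero or of the form $U^j\alpha_{u'}\beta_{v'}$ with $j\ge1$, unless $u-v\in\{0,\pm2\}$.

Define $\F[U]$--linear operators $A_u=\alpha_u\alpha^{-1}$ on $W_0'$. Summing the first relation over $u$ yields $\alpha\beta_v=\alpha_v\beta$. Hence $\alpha_u\beta_v=A_u\alpha\beta_v=A_uA_v\,\alpha\beta$. Since $\alpha\beta$ is invertible, we obtain
\begin{equation}\label{operators}
A_uA_v=A_vA_u,\qquad\sum_uA_u=1,\qquad A_{u+2}A_{u-2}=UA_u^2.
\end{equation}
Moreover $A_uA_v$ is nilpotent unless $u-v\in\{0,\pm2\}$.

By step 1 and theorem \ref{cobordism} (4), every $A_u$ preserves the subspaces $W_0'\cap W^{L'}(M,\lambda)$ for $L'\in\Lambda$ with $L'\le L$. By (a) and the choice of $\Lambda$, these subspaces form a flag whose dimensions increase by at most one at each step. Thus all eigenvalues of the $A_u$ lie in $\F=\{0,1\}$.

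Consider a common generalized eigenspace of the $A_u$. The number of indices $u$ with eigenvalue $1$ on it is odd, because the $A_u$ add up to $1$. Any two such indices differ by exactly $2$, so there are at most two of them. Hence there is exactly one. We obtain a splitting
\begin{equation}\label{splitting}
W_0'=\bigoplus_uP_u
\end{equation}
which is invariant under $U$ and all the operators. On $P_u$ the operator $A_u$ is invertible, and $A_v$ is nilpotent for $v\neq u$.

{\it Step 4: Each $P_u$ is graded. If $u$ is an odd integer, then $P_u$ vanishes in degrees greater than $D$.}

Put $Q_u=\alpha^{-1}P_u$. Then $\alpha_u:Q_u\to P_u$ is bijective, and $\alpha_vQ_u\subset\alpha_uQ_u$ for all $v$. Let $Q'\subset W_1'$ be the span of the homogeneous components of the elements of $Q_u$. Since all $\alpha_v$ are homogeneous, we still have $\alpha_vQ'\subset\alpha_uQ'$. The space $P'=\alpha Q'$ therefore satisfies $P'\subset\alpha_uQ'=A_uP'$. Counting dimensions gives $P'=A_uP'$. As $A_u$ is nilpotent on the other summands of (\ref{splitting}), it follows that $P'\subset P_u$. So $Q'=Q_u$. Hence $Q_u$ is graded, and so is $P_u=\alpha_uQ_u$.

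Now let $u$ be an odd integer with $P_u\neq0$. Write $\{v,w\}=\{u-2,u+2\}$ with $|v|<|w|$. On $P_u$ we consider
\[
a=A_vA_u^{-1}=\alpha_v\circ(\alpha_u|_{Q_u})^{-1},\qquad b=A_wA_u^{-1}.
\]
By (\ref{operators}) we have $ba=U$. The operator $a$ is nilpotent. By (\ref{degree}) it is homogeneous of degree
\[
(u^2-v^2)/4=|u|-1\ge0.
\]
So it maps the part of $P_u$ of highest degree into itself, and it kills a nonzero element $y$ of that part. Then $Uy=bay=0$. By the definition of $D$, the highest degree is at most $D$.

{\it Step 5: The contradiction.}

We claim that there is a torsion \spinc\ structure $\ft$ on $M$ such that $\langle c_1(\fs),\Sigma_1\rangle$ is an odd integer for every extension $\fs$ of $\ft$ over $X_{0,1}$. Since $\LL$ has order $q$ in $H_1(M)$, the exact sequence of the pair gives
\[
H_2(X_{0,1};\Z)=H_2(M;\Z)\oplus\Z\cdot q\Sigma_1.
\]
So there is $c\in H^2(X_{0,1};\Z)$ which vanishes on $H_2(M;\Z)$ and has the value $1$ on $q\Sigma_1$. Its restriction to $M$ is torsion. Extend any torsion \spinc\ structure on $M$ to a structure $\fs_0$ on $X_{0,1}$. Then
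\[
\langle c_1(\fs_0),q\Sigma_1\rangle\equiv q\Sigma_1\cdot q\Sigma_1\equiv q\pmod 2.
\]
After adding a multiple of $c$ to $\fs_0$ we thus have $\langle c_1(\fs_0),\Sigma_1\rangle=1$, and $\ft=\fs_0|_M$ is still torsion. Any other extension of $\ft$ differs from $\fs_0$ by a multiple of the generator of $H^2(X_{0,1},M;\Z)$. This generator has the value $\pm1$ on $\Sigma_1$, which proves the claim.

Let $x\in W_0'\cap H(M,\ft)$ be a homogeneous element as in (b), so that $\deg x>D$. Decompose it as $x=\sum x_u$ according to (\ref{splitting}). If $u$ is not an odd integer, then $x_u$ lies in the image of $\alpha_u$ and so has no component in $H(M,\ft)$. If $u$ is an odd integer, then $x_u$ has no component in the degree of $x$, by step 4. Hence $x=0$. This contradiction proves theorem \ref{quantitative}. \qed

{\bf Remark:} Consider the boundary of the ellipsoid $\{\pi|z_1|^2+\pi|z_2|^2/h\le1\}$ with $h>1$ irrational. Here $r=1$, the differential vanishes, and the second generator has action $1$, see \cite{Hutchings}. Theorem \ref{quantitative} then gives a chord of length at most $1$. The Legendrian circles on the torus $\{|z_1|=|z_2|\}$ have no chord shorter than $h/(h+1)$. So the bound is asymptotically sharp in this family.

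It remains to choose $L$ and $T$ uniformly and to remove the genericity assumptions.

{\bf Proof of theorem \ref{main-result}:} Fix a nondegenerate positive multiple $\lambda_0$ of $\lambda$. Choose $\kappa>1$ such that $\kappa^{-1}\lambda_0<f\lambda<\kappa\lambda_0$ for all $f:M\to[1/K,K]$. There are only finitely many torsion \spinc\ structures on $M$. By theorems \ref{monopole} (2) and \ref{taubes} there is therefore a number $L_0$ such that $W^{L_0}(M,\lambda_0)$ satisfies (b). Put $L_1=\kappa(\kappa L_0+1)$. The space $ECH^{L_1}(M,\lambda_0)$ is finite dimensional. So there is $L_2>L_1$ such that each of its classes which vanishes in $H(M)$ vanishes in $ECH^{L_2}(M,\lambda_0)$. We claim that
\[
C(\lambda,K)=\kappa L_2+1
\]
has the required property.

Write $C$ for this number, and suppose that $\LL$ has no chord of $X_{f\lambda}$ of length at most $C$. By compactness the same holds for every positive multiple $\lambda'$ of $\lambda$ which is sufficiently $C^\infty$--close to $f\lambda$. We may choose $\lambda'$ nondegenerate and such that different generators of action at most $C$ have different actions. Indeed, start with a nondegenerate form. Multiply it by a function close to $1$ which is constant near each simple orbit of period at most $C+1$, so that these periods become rationally independent. A further, much smaller, perturbation restores nondegeneracy of the longer orbits. We still have $\kappa^{-1}\lambda_0<\lambda'<\kappa\lambda_0$.

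Choose $L\in(\kappa L_0,\kappa L_0+1)$ and $T\in(\kappa L_2,C)$ outside $\Spec(\lambda')$. Condition (a) holds by construction. The regions between $\kappa\lambda_0$, $\lambda'$ and $\kappa^{-1}\lambda_0$ in the symplectization are exact cobordisms which induce the identity on $H(M)$. Together with scaling they give $W^{L_0}(M,\lambda_0)\subset W^L(M,\lambda')$, which is condition (b). By theorem \ref{cobordism} (2) they also factor the natural map from $ECH^L(M,\lambda')$ to $ECH^T(M,\lambda')$ as
\[
ECH^L(M,\lambda')\to ECH^{L_1}(M,\lambda_0)\to ECH^{L_2}(M,\lambda_0)\to ECH^T(M,\lambda'),
\]
compatibly with the maps to $H(M)$. This proves condition (c). Theorem \ref{quantitative} now provides a chord of $X_{\lambda'}$ of length at most $T<C$, a contradiction. \qed

{\bf Proof of corollary \ref{distinct}:} Take $C$ from theorem \ref{main-result}, and let $P$ be the union of the periodic orbits of period at most $C$. There are finitely many of them by nondegeneracy. A chord of length at most $C$ with equal end points lies in $P$, so it cannot start on a knot in $M\setminus P$. \qed

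{\bf Proof of corollary \ref{isotopy}:} The trace of the family is an embedded annulus on which $\lambda=h\,dt$ with $1/K\le h\le K$. Extend $1/h$ to a smooth function $f:M\to[1/(2K),2K]$. The form $f\lambda$ restricts to $dt$ on the annulus, so $d(f\lambda)$ vanishes on it. Hence $X_{f\lambda}$ is tangent to the annulus and satisfies $dt(X_{f\lambda})=1$. Its flow carries $x_0(S^1)$ onto $x_t(S^1)$. Thus $x_0(S^1)$ has no chord of length at most $T$, and theorem \ref{main-result} gives $T<C(\lambda,2K)$. \qed

\begin{thebibliography}{99}

\bibitem{Abbas} C. Abbas, {\it The Chord Problem and a new method of filling by pseudoholomorphic curves}, arXiv:math/0111142.

\bibitem{Arnold} V.I. Arnold, {\it First steps in symplectic topology}, Russian Math. Surveys 41 (1986), no. 6, 1--21.

\bibitem{BC} F. Bro\'ci\'c and D. Cant, {\it Lengths of Reeb chords and Viterbo restriction}, arXiv:2606.16270.

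\bibitem{Cieliebak} K. Cieliebak, {\it Handle attaching in symplectic homology and the Chord Conjecture}, J. Eur. Math. Soc. 4 (2002), 115--142.

\bibitem{CHR} V. Colin, U. Hryniewicz and A. Rechtman, {\it Homoclinic orbits, Reeb chords and nice Birkhoff sections for Reeb flows in 3D}, arXiv:2501.11725.

\bibitem{CGHR} D. Cristofaro-Gardiner, M. Hutchings and V.G.B. Ramos, {\it The asymptotics of ECH capacities}, Invent. Math. 199 (2015), 187--214.

\bibitem{FS} R. Fintushel and R. Stern, {\it Immersed spheres in 4-manifolds and the immersed Thom conjecture}, Turkish J. Math. 19 (1995), 145--157.

\bibitem{Geiges} H. Geiges, {\it An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem{GZ} K. Guo and Z. Zhou, {\it The Arnol'd chord conjecture for $ST^*T^3$}, arXiv:2606.15318.

\bibitem{Hutchings} M. Hutchings, {\it Lecture notes on embedded contact homology}, in: Contact and symplectic topology, Bolyai Soc. Math. Stud. 26, 2014, 389--484.

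\bibitem{HT1} M. Hutchings and C.H. Taubes, {\it Proof of the Arnold chord conjecture in three dimensions I}, Math. Res. Lett. 18 (2011), 295--313.

\bibitem{HT2} M. Hutchings and C.H. Taubes, {\it Proof of the Arnold chord conjecture in three dimensions, II}, Geom. Topol. 17 (2013), 2601--2688.

\bibitem{Kang} J. Kang, {\it On the strong Arnold chord conjecture for convex contact forms}, arXiv:2304.07016.

\bibitem{KM} P. Kronheimer and T. Mrowka, {\it Monopoles and three-manifolds}, Cambridge University Press, 2007.

\bibitem{KMOS} P. Kronheimer, T. Mrowka, P. Ozsv\'ath and Z. Szab\'o, {\it Monopoles and lens space surgeries}, Ann. of Math. 165 (2007), 457--546.

\bibitem{Mohnke} K. Mohnke, {\it Holomorphic disks and the chord conjecture}, Ann. of Math. 154 (2001), 219--222.

\bibitem{Shelukhin} E. Shelukhin, {\it On orderability and the chord conjecture}, arXiv:2608.10493.

\bibitem{Taubes98} C.H. Taubes, {\it The structure of pseudo-holomorphic subvarieties for a degenerate almost complex structure and symplectic form on $S^1\times B^3$}, Geom. Topol. 2 (1998), 221--332.

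\bibitem{Taubes} C.H. Taubes, {\it Embedded contact homology and Seiberg--Witten Floer cohomology I--V}, Geom. Topol. 14 (2010), 2497--3000.

\bibitem{Weinstein} A. Weinstein, {\it Contact surgery and symplectic handlebodies}, Hokkaido Math. J. 20 (1991), 241--251.

\bibitem{Zhou} Z. Zhou, {\it On the minimal symplectic area of Lagrangians}, J. Symplectic Geom. 20 (2022).

\end{thebibliography}

\end{document}
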